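\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{lemmaA}{Lemma A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\DeclareMathOperator{\avg}{avg}

\title[Weak observability from measurable sets]{On Weak Observability of Waves from Measurable Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a wave on a closed Riemannian manifold from its restriction to $(0,T)\times\omega$, where $\omega$ is only measurable. A conjecture of Burq and G\'erard says that exact observability holds if and only if $\omega$ fills a fixed proportion of every thin tube around a geodesic segment of some fixed length. They proved necessity. We prove sufficiency up to an arbitrarily small loss of derivatives, in every dimension, for every smooth metric, and in every time larger than that length. As a consequence, a bounded damping satisfying their condition makes the energy of regular waves decay faster than any power of time. The main tool is a decoupling inequality for geometric means, which we derive from the formulas of Jensen and Plancherel.
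\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\geq2$. Put $X=L^2(M)$ and $A=\sqrt{-\Delta}$, and denote the Sobolev norms by $\|z\|_\beta=\|(1+A)^\beta z\|_X$, $\beta\in\R$. Let $\omega\subset M$ be a measurable set, let $Y=L^2(\omega)$, and write $\|z\|_Y$ for the norm of the restriction of $z$ to $\omega$. We consider the observation system
\begin{equation}\label{maineq}
\left\{\begin{array}{l}
\partial_t^2z-\Delta z=0,\\
z(0)=z_0,\quad \partial_tz(0)=z_1,\\
y(t)=z(t)|_\omega .
\end{array}\right.
\end{equation}
The associated inverse problem is to determine $(z_0,z_1)$ from the output on $(0,T)$. Its stability is measured as follows.

\begin{definition}
The system \eqref{maineq} is observable in time $T$ with loss $\beta\geq0$ if there is $C>0$ such that
\begin{equation}\label{wobs}
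\|z_0\|_{-\beta}^2+\|z_1\|_{-1-\beta}^2\leq C\int_0^T\|z(t)\|_Y^2\,dt
\qquad\text{for all }(z_0,z_1)\in L^2(M)\times H^{-1}(M).
\end{equation}
The case $\beta=0$ is exact observability.
\end{definition}

\begin{remark}
Let $\lambda(z_0)=\langle Az_0,z_0\rangle_X\|z_0\|_X^{-2}$. Taking $z_1=iAz_0$ in \eqref{wobs} and using convexity, we get
\[
c\,(1+\lambda(z_0))^{-2\beta}\|z_0\|_X^2\leq\int_0^T\|e^{itA}z_0\|_Y^2\,dt .
\]
This is weak observability in the sense of Ammari and Triki \cite{AT}, with $\psi(\lambda)=c(1+\lambda)^{-2\beta}$ and a time that does not depend on the state.
\end{remark}

When $\omega$ is open and meets every geodesic, the system is exactly observable, by the theorems of Rauch and Taylor \cite{RT} and of Bardos, Lebeau and Rauch \cite{BLR}. For continuous observation weights this geometric condition is also necessary \cite{BG1}. These results rest on microlocal analysis, which tests the energy of a wave against continuous functions and gives no lower bound on a set with empty interior.

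For measurable sets, Burq and G\'erard \cite{BG2} introduced a generalized geometric control condition, recalled in Definition \ref{ggcc}. They proved that it is necessary for uniform stabilization, which is equivalent to exact observability \cite{Ha}, and conjectured that it is sufficient. They verified this for finite unions of polygons in two-dimensional tori. Rouveyrol \cite{Ro} studied polyhedra in tori of higher dimension. For a general measurable set satisfying the condition, the best result we know of is the one valid for all sets of positive measure: a loss exponential in the frequency, and logarithmic decay of damped waves \cite{BM}. Related results for the Schr\"odinger equation on tori can be found in \cite{BZw,BZh}.

The difficulty is one of scales. A wave of frequency $1/h$ follows geodesics at resolution $h^{1/2}$. Between the scales $h$ and $h^{1/2}$ it forms interference patterns, and a measurable set might lie in their dark regions. Our objective is to show that the regions which are dark by a power of $h$ occupy a vanishing proportion of the tubes that carry the wave.

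Section \ref{sec2} states the main results. In Section \ref{sec3} we deduce the main theorem from a high frequency estimate. Section \ref{sec4} proves the decoupling inequality, and Section \ref{sec5} uses it to prove the high frequency estimate. Section \ref{sec6} treats the Schr\"odinger equation and damped waves. The Appendix contains two elementary facts on plurisubharmonic functions.

\section{Main results}\label{sec2}

\begin{definition}\label{ggcc}
The set $\omega$ satisfies the generalized geometric control condition in time $T_0>0$ if
\begin{equation}\label{G}
\liminf_{r\to0}\ \inf_\gamma\int_0^{T_0}\frac{|\omega\cap B(\gamma(t),r)|}{|B(\gamma(t),r)|}\,dt>0,
\end{equation}
where $\gamma$ ranges over the unit speed geodesics.
\end{definition}

\begin{remark}
In \cite{BG2} the condition is written with the proportion of $\omega$ in the $r$-neighborhood of $\gamma([0,T_0])$. The two forms are equivalent. Indeed, this neighborhood has volume comparable to $r^{d-1}$, and the function $\int_0^{T_0}\mathbf 1_{B(\gamma(t),r)}\,dt$ is at most $Cr$ on it, zero outside it, and at least $r/2$ on the $r/2$-neighborhood. The condition allows nowhere dense sets, such as $(E\times\mathbb T)\cup(\mathbb T\times E)\subset\mathbb T^2$ with $E$ a Cantor set of positive measure.
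\end{remark}

\begin{theorem}\label{main}
Assume that the measurable set $\omega$ satisfies \eqref{G}, and let $\eps>0$.
\begin{itemize}
\item[(1)] The system \eqref{maineq} is observable with loss $\eps$ in every time $T>T_0$.
\item[(2)] There is $C>0$ such that the following Hautus-type inequality holds:
\begin{equation}\label{hautus}
\|z\|_X\leq C(1+|\lambda|)^\eps\big(\|(A-\lambda)z\|_X+\|z\|_Y\big),\qquad\lambda\in\R,\quad z\in H^1(M).
\end{equation}
\end{itemize}
\end{theorem}

The conjecture of Burq and G\'erard corresponds to $\eps=0$. We do not prove this endpoint.

\medskip

Theorem \ref{main} rests on an inequality for trigonometric polynomials. For $d\geq0$, let $\cE_d$ be the space of finite sums
\[
F(t,x)=\sum c_{\tau,\xi}\,e^{i(\xi\cdot x-\tau t)},\qquad (t,x)\in\R\times\R^d,
\]
whose real frequencies satisfy $\tau\geq|\xi|^2/2$. For $s>0$ and $v\in\R^d$ put $q_v=\tau-v\cdot\xi+|v|^2/2$ and
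\begin{equation}\label{window}
F_{s,v}(t,x)=\sum c_{\tau,\xi}\,e^{-sq_v}e^{i(\xi\cdot x-\tau t)}=e^{-s|v|^2/2}F(t-is,x-isv).
\end{equation}
Since $q_v=(\tau-|\xi|^2/2)+|\xi-v|^2/2$, this is the part of $F$ near the cap of radius $s^{-1/2}$ centered at $v$ on the paraboloid. We write $\cM$ for the mean value of an almost periodic function, and
\[
L(\zeta)=\log(1+|\zeta|^2).
\]

\begin{theorem}\label{dec}
Let $d\geq0$ and $p,R,\eps>0$. For all sufficiently large $S$ and all $F\in\cE_d$ with $\|F\|_\infty\leq S^p$,
\begin{equation}\label{deceq}
\int_{|v|\leq R}\exp\big(\cM L(S^{d/4}F_{S,v})\big)\,dv\leq S^\eps\exp\big(\cM L(F)\big).
\end{equation}
\end{theorem}

\begin{remark}
Inequality \eqref{deceq} is an analogue, at the exponent $0$, of the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD}. For a periodic Schr\"odinger wave $F$ with spatial frequencies at most $N$ and $\cM|F|^2=1$, their theorem implies that $|F|\geq N^{-\eps}$ on a proportion $N^{-o(1)}$ of space-time. Theorem \ref{dec}, applied to $NF$ after rescaling, with $S=N^3$, gives this on a proportion $1-o(1)$. Observation from a measurable set requires information of the second kind. In one space dimension, stronger periodic estimates go back to Nazarov \cite{Na}.
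\end{remark}

\section{Proof of the main Theorem \ref{main}}\label{sec3}

The main step is the following estimate, proved in Section \ref{sec5}.

\begin{theorem}\label{high}
Assume \eqref{G}, and let $T>T_0$ and $0<\delta<1$. If $h>0$ is small enough and $u_0$ lies in the spectral subspace $\{|hA-1|\leq h^{1/2}\}$, then
\[
\int_0^T\|e^{ith\Delta/2}u_0\|_Y^2\,dt\geq h^\delta\|u_0\|_X^2 .
\]
\end{theorem}

We deduce Theorem \ref{main} by standard arguments. We may assume $\eps<1/2$, and we take $\delta=2\eps$. Note that $|\omega|>0$, so no nonzero eigenfunction vanishes on $\omega$: it would vanish to infinite order at a density point, contradicting \cite{Ar}.

\begin{proof}[Proof of (2)]
Let $\lambda$ be large and $h=1/\lambda$. Let $z'$ be the spectral projection of $z$ on $\{|A-\lambda|\leq1\}$. Then
\[
\|z-z'\|_X\leq\|(A-\lambda)z\|_X,\qquad \|e^{it\lambda/2}e^{ith\Delta/2}z'-z'\|_X\leq2|t|\,\|(A-\lambda)z\|_X ,
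\]
and Theorem \ref{high} applied to $z'$ gives \eqref{hautus}. For $\lambda\leq-1$ the inequality is trivial. If it failed on a bounded range of $\lambda$, compactness would produce an eigenfunction vanishing on $\omega$.
\end{proof}

\begin{proof}[Proof of (1)]
Write $\mathbf z=(z_0,z_1)$, $|\mathbf z|_\beta=\|z_0\|_\beta+\|z_1\|_{\beta-1}$ and $z=e^{itA}z_++e^{-itA}z_-+c_0+c_1t$. Choose a compact interval $I\subset(0,T)$ longer than $T_0$, and $\chi\in C_c^\infty(0,T)$ equal to $1$ near $I$. Fix $0\ne\eta\in C_c^\infty(-1,1)$ and put $\eta_\lambda(\tau)=\eta(\lambda^{-1/4}(\tau-\lambda))$. For large $\lambda$,
\[
\eta_\lambda(\pm D_t)z=e^{\pm itA}\eta_\lambda(A)z_\pm .
\]
On the range of $\eta_\lambda(A)$ we have $hA^2/2=A-\lambda/2+O(\lambda^{-1/2})$, where $h=1/\lambda$. Theorem \ref{high}, applied on $I$ and combined with complex conjugation, therefore gives for every $n$
\begin{equation}\label{piece}
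\|\eta_\lambda(A)z_\pm\|_X^2\leq C\lambda^{2\eps}\int_\R\|\eta_\lambda(\pm D_t)(\chi z)\|_Y^2\,dt+C_n\lambda^{-n}|\mathbf z|_{-1}^2 .
\end{equation}
The last term accounts for $(1-\chi)z$. To bound it, write $z=(1-\partial_t^2)(1-\Delta)^{-1}z$, integrate by parts, and use the rapid decay of the kernel of $\eta_\lambda(\pm D_t)$ at distances beyond $\lambda^{-1/4}$. In particular \eqref{piece} holds whenever $|\mathbf z|_{-1}<\infty$. Multiplying it by $\lambda^{-2\eps-1/4}$ and integrating in $\lambda$, we obtain
\begin{equation}\label{compact}
|\mathbf z|_{-\eps}^2\leq C\int_0^T\|z(t)\|_Y^2\,dt+C|\mathbf z|_{-1}^2 .
\end{equation}

We remove the last term as in \cite{BLR}. Let $\mathcal N$ be the space of data with $|\mathbf z|_{-1}<\infty$ such that the smooth function $\int f(t)z(t)\,dt$ vanishes almost everywhere on $\omega$ for each $f\in C_c^\infty(0,T)$. If \eqref{wobs} failed for $\beta=\eps$, then \eqref{compact} and a weak limit would show that $\mathcal N\neq\{0\}$. By \eqref{piece}, every norm $|\cdot|_\beta$ is bounded on $\mathcal N$ by a multiple of $|\cdot|_{-1}$. Hence $\mathcal N$ is finite dimensional and consists of smooth data. It is invariant under $(z_0,z_1)\mapsto(z_1,\Delta z_0)$, so it contains an eigenvector of this map. This gives an eigenfunction of $\Delta$ vanishing on $\omega$, a contradiction.
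\end{proof}

\section{Decoupling for geometric means}\label{sec4}

In this section we prove Theorem \ref{dec}. We let $S\to\infty$ and put $\Lambda=\log S$. The auxiliary scales $K$ and $N$ are comparable to fixed positive powers of $S$. All trigonometric polynomials are bounded by a fixed power of $S$, so that $L(F)=O(\Lambda)$. Constants and $o(1)$ terms may depend on these powers, but not on the polynomials. We write $\avg_Q$ for the average over $Q$.

\subsection*{Preliminaries}
Let $F\in\cE_d$. The function $\zeta\mapsto e^{-i\zeta|v|^2/2}F(t+\zeta,x+\zeta v)$ is bounded and holomorphic in the lower half-plane, because $q_v\geq0$. Hence $\|F_{s,v}\|_\infty\leq\|F\|_\infty$, and Jensen's inequality gives
\begin{equation}\label{jensen}
L(F_{s,v})\leq P_{s,v}L(F),\qquad P_{s,v}\psi(t,x):=\frac1\pi\int_\R\psi(t+t',x+t'v)\,\frac{s\,dt'}{s^2+t'^2}.
\end{equation}
Holomorphic extension in time is used in a qualitative way in \cite{BZh}.

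The space $\cE_d$ is invariant under rotations in $x$ and under the rescaling
\[
F^{s,v}(t,x)=e^{-i(\sqrt s\,v\cdot x+s|v|^2t/2)}F(st,\sqrt s\,x+stv).
\]
Direct computation gives
\begin{equation}\label{scale}
\begin{gathered}
|(F^{s,v})_{k,w}(t,x)|=|F_{ks,\,v+w/\sqrt s}(st,\sqrt s\,x+stv)|,\\
(F_{1,0})_{K,w}=e^{-K|w|^2/(2K+2)}F_{K+1,\,Kw/(K+1)} .
\end{gathered}
\end{equation}
By \eqref{window}, $|F_{1,0}|\leq C\|F\|_\infty$ at complex points whose imaginary parts are at most $1/2$. Let $\cD$ be a fixed differential operator with constant coefficients. Cauchy's estimates and Lemma A(i), with $r=\Lambda^{-3}$, give
\begin{equation}\label{deriv}
\avg_QL(\cD F_{1,0})\leq\avg_QL(F_{1,0})+C\log\Lambda
\end{equation}
for every bounded convex set $Q$ containing a unit ball. The same then holds for $\cM$.

Call $\kappa\geq0$ \emph{admissible} if Theorem \ref{dec} holds in dimension $d$, for all $p,R,\eps$, with $S^{\kappa+\eps}$ in place of $S^\eps$. By \eqref{jensen}, $d/2$ is admissible, which settles the case $d=0$. There is a least admissible exponent, and we shall show that it is $0$.

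\subsection*{Localization and iteration}

\begin{lemma}\label{local}
Let $\kappa$ be admissible, and let $Q$ be a translate of $[-K^2,K^2]^{1+d}$. Let $G$ be a trigonometric polynomial, bounded by a fixed power of $K$, whose frequencies satisfy $|\xi|\leq K^{1/4}$ and $\tau\geq|\xi|^2/2-1/K$. Then, with $G_{K,w}$ defined by \eqref{window},
\[
\int_{|w|\leq2}\exp\big(\avg_QL(K^{d/4}G_{K,w})\big)\,dw\leq K^{\kappa+o(1)}\exp\big(\avg_QL(G)\big).
\]
\end{lemma}

\begin{proof}
Let $Q'$ be the set of points of $Q$ at distance at least $K^{7/4}$ from $\partial Q$. Let $\chi$ be the convolution of $\mathbf 1_{Q'}$ with a Schwartz approximate identity at scale $K^{3/2}$ that has compactly supported Fourier transform. Let $\widetilde G$ be the periodization of $\chi G$ with period cell $Q$. It is a trigonometric polynomial whose frequencies are within $O(K^{-3/2})$ of those of $G$. Hence $e^{-2it/K}\widetilde G\in\cE_d$. This modulation multiplies $|\widetilde G_{K,w}|$ by $e^{-2}$.

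On $Q$ we have $|\widetilde G|\leq C|G|+O(K^{-\infty})$. By \eqref{window}, $\widetilde G_{K,w}$ is the periodization of $\chi(\cdot-iK(1,w))G_{K,w}$. So it equals $G_{K,w}+O(K^{-\infty})$ at the points of $Q$ at distance at least $2K^{7/4}$ from $\partial Q$. The other points form a proportion $O(K^{-1/4})$ of $Q$, and contribute $o(1)$ to the averages. It remains to apply the admissibility of $\kappa$ at scale $K$.
\end{proof}

Fix $F\in\cE_d$ and an integer $J$. Put $\varphi=L(F)$, $\varphi_{s,v}=L(s^{d/4}F_{s,v})$, and
\[
B_{s,v}\psi(t,x)=\avg_{(t',x')\in[-K^2,K^2]^{1+d}}\,\psi(t+st',\,x+\sqrt s\,x'+st'v).
\]
Set
\[
s_j=(K+1)^j,\qquad S_1=s_{J+6},\qquad V_v=P_{S_1-s_J,v}\,B_{s_J,v}\,\varphi .
\]
Thus $V_v$ is an average of $\varphi$ over tubes of velocity $v$, and $\cM V_v=\cM\varphi$. The next proof follows the pattern of refined decoupling \cite{GIOW}.

\begin{lemma}\label{refined}
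If $\kappa$ is admissible, then
\[
\int_{|v|\leq R+1}\cM\exp(\varphi_{S_1,v}-V_v)\,dv\leq S_1^{\kappa+o(1)}K^{3d}.
\]
\end{lemma}

\begin{proof}
Let $s=s_j$ and $s'=s_{j+1}$. The function $s^{d/4}(F^{s,v})_{1,0}$ is obtained from $s^{d/4}F^{s,v}$ by the multiplier $e^{-\tau}$. Cutting this multiplier smoothly to $\tau\leq\sqrt K/2$ changes the function by an element of $\cE_d$ of size $O(K^{-\infty})$. Lemma \ref{local} applies to what remains. By \eqref{scale} it gives the pointwise inequality
\begin{equation}\label{step}
s^{d/2}\int_{|v'-v|\leq s^{-1/2}}\exp(B_{s,v}\varphi_{s',v'})\,dv'\leq K^{\kappa+o(1)}\exp(B_{s,v}\varphi_{s,v}).
\end{equation}
For these $v'$, the operator $B_{s',v'}B_{s,v}-B_{s',v'}$ has norm $O(K^{-1/2})$ on $L^\infty$. By convexity, it follows that
\[
\cM\exp(B_{s',v'}\psi)\leq C\,\cM\exp(B_{s,v}\psi)\qquad\text{whenever }\psi=O(\Lambda).
\]
Put $R_0=R+3$, $R_{j+1}=R_j-s_j^{-1/2}$ and
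\[
I_j=\int_{|v|\leq R_j}\cM\exp\big(B_{s_j,v}(\varphi_{s_j,v}-\varphi)\big)\,dv .
\]
Multiply \eqref{step} by $\exp(-B_{s,v}\varphi)$, take the mean and integrate in $v$. This gives $I_{j+1}\leq K^{\kappa+o(1)}I_j$. Moreover $I_0\leq C$, by \eqref{jensen} and because $B_{1,v}P_{1,v}-B_{1,v}=O(K^{-1})$ on $L^\infty$. Hence $I_J\leq S_1^{\kappa+o(1)}$.

Write $B=B_{s_J,v}$ and $P=P_{S_1-s_J,v}$. We claim that $\varphi_{S_1,v}\leq B\varphi_{S_1,v}+C$ everywhere. In the variables of $F^{S_1,v}$, the box defining $B$ has half-sides at most $1/K$. Dilate it to $[-1,1]^{1+d}$. Then $\varphi_{S_1,v}$ extends to a plurisubharmonic function of size $O(\Lambda)$ on the polydisc of radius $K/2$. Its maximum $\mu(\rho)$ on the polydisc of radius $\rho$ is convex in $\log\rho$, so $\mu(4)-\mu(2)\leq C\Lambda/\log K\leq C$. The claim follows from Lemma A(ii).

By \eqref{jensen}, $\varphi_{S_1,v}\leq P\varphi_{s_J,v}+3d\log(K+1)$. Therefore
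\[
\varphi_{S_1,v}-V_v\leq PB(\varphi_{s_J,v}-\varphi)+3d\log K+C .
\]
By convexity, the integral in the statement is at most $CK^{3d}I_J$.
\end{proof}

\subsection*{Reduction of the dimension}
The next lemma shows that, except for very few velocities, $V_v$ is almost constant in some spatial direction. It is a determinant form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{averaging}
Let $\Gamma(v)=S_1\,\cM(\nabla_xV_v\otimes\nabla_xV_v)$. Then
\[
\int_{\R^d}\det\Gamma(v)\,dv\leq CS_1^{-d/2}K^d\Lambda^{2d}.
\]
\end{lemma}

\begin{proof}
Let $\widehat\varphi(\tau,\xi)$ be the Fourier coefficients of $\varphi$, so that $\sum|\widehat\varphi|^2\leq C\Lambda^2$. The multiplier of $B_{s_J,v}$ has modulus at most $\min(1,CK/(\sqrt{S_1}|\xi|))$. That of $P_{S_1-s_J,v}$ is $e^{-(S_1-s_J)|\tau-v\cdot\xi|}$. By Parseval's formula,
\[
\Gamma(v)\leq CK\sqrt{S_1}\sum_{\xi\neq0}|\widehat\varphi(\tau,\xi)|^2\,e^{-S_1|\tau-v\cdot\xi|}\,\frac{\xi\otimes\xi}{|\xi|}.
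\]
Expand the determinant of the right-hand side by the Cauchy--Binet formula. Only linearly independent $\xi_1,\dots,\xi_d$ contribute, and for them
\[
\frac{\det(\xi_1,\dots,\xi_d)^2}{|\xi_1|\cdots|\xi_d|}\int_{\R^d}\prod_{i=1}^de^{-S_1|\tau_i-v\cdot\xi_i|}\,dv
=\Big(\frac2{S_1}\Big)^d\,\frac{|\det(\xi_1,\dots,\xi_d)|}{|\xi_1|\cdots|\xi_d|}\leq\Big(\frac2{S_1}\Big)^d .
\]
Summing over the frequencies proves the lemma.
\end{proof}

\begin{lemma}\label{reduction}
Assume that Theorem \ref{dec} holds in dimension $d-1$. Let $G\in\cE_d$, and let $V=O(\Lambda)$ be a smooth real quasi-periodic function with $\cM|\partial_{x_1}V|^2\leq N^{-2}$. Then
\[
\int_{|w|\leq2}\exp\big(\cM L(N^{d/4}G_{N,w})\big)\,dw\leq N^{o(1)}\,e^{\cM V}\,\cM\exp(L(G)-V).
\]
\end{lemma}

\begin{proof}
Let $T_y$ denote the substitution $x_1\mapsto x_1-\sqrt Ny$. For $a\in\R$ define
\[
G^a=\big(1+i\sqrt N(D_{x_1}-a)\big)^{-1}G=\int_0^\infty e^{-y+i\sqrt Nay}\,T_yG\,dy\ \in\cE_d .
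\]
Write $w=(a,w')$ and $x=(x_1,x')$. The rescaling with parameters $(N,w)$ turns $1+i\sqrt N(D_{x_1}-a)$ into $1+\partial_{x_1}$. So \eqref{deriv} gives
\[
\cM L(N^{d/4}G_{N,w})\leq\cM L(N^{d/4}(G^a)_{N,w})+C\log\Lambda .
\]

For $b\in\R$ put $H(t,x')=N^{1/4}e^{-ita^2/2}G^a(t,b+at,x')$. Its frequencies are $(\tau-a\xi_1+a^2/2,\xi')$, so $H\in\cE_{d-1}$. Moreover
\[
|H_{N,w'}(t,x')|=N^{1/4}|(G^a)_{N,w}(t,b+at,x')|.
\]
Apply \eqref{deceq} to $H$, take logarithms, and take the mean in $b$. Since $f\mapsto\log\int e^f$ is convex, we get
\[
\int_{|w'|\leq2}\exp\big(\cM L(N^{d/4}(G^a)_{N,w})\big)\,dw'\leq N^{o(1)}\exp\big(\cM L(N^{1/4}G^a)\big).
\]

It remains to integrate in $a$. By Plancherel's formula,
\[
\sqrt N\int_\R|G^a|^2\,da=2\pi\int_0^\infty e^{-2y}|T_yG|^2\,dy .
\]
Let $V^*=\sup_{y\geq0}(T_yV-y)$. The supremum is attained for $y=O(\Lambda)$, so
\[
\cM V^*\leq\cM V+C\Lambda\sqrt N\,\cM|\partial_{x_1}V|\leq\cM V+1 .
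\]
Using convexity, and then $e^{-V^*}\leq e^{y}\,T_ye^{-V}$, we conclude that
\begin{align*}
\int_{-2}^2\exp\big(\cM L(N^{1/4}G^a)\big)\,da
&\leq e^{\cM V^*}\cM\Big(e^{-V^*}\int_{-2}^2\big(1+\sqrt N|G^a|^2\big)\,da\Big)\\
&\leq Ce^{\cM V}\cM\big(e^{-V}(1+|G|^2)\big).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
We argue by induction on $d$. Suppose that the least admissible exponent $\kappa$ is positive, and put $\eta=\kappa/(3d)$. Given $J$ and a large $S$, define $S_1,N,K$ by
\[
S=S_1(N+1),\qquad N=S_1^\eta,\qquad S_1=(K+1)^{J+6}.
\]
Let
\[
E(v)=S_1^{d/2}\int_{|v'-v|\leq S_1^{-1/2}}\exp\big(\cM\varphi_{S,v'}-\cM\varphi\big)\,dv' .
\]
The left-hand side of \eqref{deceq} is at most $Ce^{\cM\varphi}\int_{|v|\leq R+1}E(v)\,dv$. We distinguish two cases.

(i) The matrix $\Gamma(v)$ has an eigenvalue at most $N^{-2}$. After a rotation, Lemma \ref{reduction} applies to $G=S_1^{d/4}(F^{S_1,v})_{1,0}$ and to $V_v$ written in the same variables. By \eqref{scale}, $E(v)\leq N^{o(1)}\cM\exp(\varphi_{S_1,v}-V_v)$. By Lemma \ref{refined}, these $v$ contribute at most $S_1^{\kappa+o(1)}K^{3d}$.

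(ii) All eigenvalues of $\Gamma(v)$ exceed $N^{-2}$. By Lemma \ref{averaging}, these $v$ form a set of measure at most $CS_1^{-d/2}K^d\Lambda^{2d}N^{2d}$. By \eqref{jensen}, $E(v)\leq CS^{d/2}$. So they contribute at most $K^dN^{3d}=K^dS_1^\kappa$.

It follows that $(\kappa+3d/J)/(1+\eta)$ is admissible. For large $J$ this is less than $\kappa$, a contradiction.
\end{proof}

\section{Proof of the high frequency estimate}\label{sec5}

We now prove Theorem \ref{high}. Normalize $\|u_0\|_X=h^{-1}$ and put
\[
u(t)=e^{ith\Delta/2}u_0,\qquad\Lambda=\log(1/h),\qquad K=h^{-\sigma},\qquad V=\delta\Lambda\,\mathbf 1_{(0,T)\times\omega}.
\]
The small constant $\sigma\in(0,1/30)$ will be chosen at the end, and $h$ is small depending on $\sigma$. By the Sobolev embedding, $h^n\nabla^nu=O(h^{-d-1})$ for every $n$. We shall estimate one quantity from above, by iterating Theorem \ref{dec}, and from below, by using \eqref{G}. The passage from flat to variable coefficients through many small steps is familiar in decoupling theory \cite{BHS}.

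\subsection*{Wave packets and moving coordinates}
Let $\pi:\cF\to M$ be the bundle of orthonormal frames $e:\R^d\to T_{\pi e}M$. For $y\in\R^d$, let $\phi^ye$ be the parallel transport of $e$ to $\exp_{\pi e}(ey)$ along the corresponding geodesic. The maps $\phi^y$ and $e\mapsto eO$, $O\in O(d)$, preserve the natural measure $de$, which we normalize to project on the Riemannian volume. Functions on $M$ are regarded as functions on $\cF$.

Fix a radial function $\chi\in C_c^\infty(\R^d)$, equal to $1$ near $0$ and supported well within the injectivity radius. Define
\begin{equation}\label{packet}
u_{s,v}(t,e)=(2\pi hs)^{-d/2}\int\chi(y)\,e^{-|y|^2/(2hs)-iv\cdot y/h}\,u(t,\pi\phi^ye)\,dy .
\end{equation}
For $t_0\in\R$, $e\in\cF$ and $|v|\leq5$, the \emph{chart at} $(t_0,e,v)$ represents $u$ by
\[
\sU(t,y)=e^{-i(v\cdot y+t|v|^2/2)/h}\,u(t_0+t,\pi\phi^y\phi^{tv}e).
\]
Thus $y$ is a normal coordinate centered at the moving point $\pi\phi^{tv}e$. Let $\sR(t)$ be the symmetric matrix in the Jacobi equation $\ddot y=-\sR y$ along this geodesic. Let $O_k$ denote smooth coefficients that vanish to order $k$ at $y=0$, with bounds uniform in all parameters.

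In normal coordinates $g^{ij}=\delta^{ij}+O_2$, and the first order part of $\Delta$ is $O_1$. The motion of the coordinates replaces $\partial_t$ by $\partial_t-b\cdot\partial_y$, where $b=v+O_2$. The usual expansions of Jacobi fields give
\[
g^{ij}v_iv_j=|v|^2+\tfrac13\sR y\cdot y+O_3,\qquad b\cdot v=|v|^2-\tfrac13\sR y\cdot y+O_3 .
\]
Hence the equation $ih\partial_tu+\frac{h^2}2\Delta u=0$ becomes
\begin{equation}\label{chart}
ih\partial_t\sU+\tfrac{h^2}2\Delta_y\sU=\big(\tfrac12\sR y\cdot y+O_3+hO_1\big)\sU+(O_2+hO_1)\,h\partial_y\sU+O_2\,(h\partial_y)^2\sU ,
\end{equation}
where $\Delta_y$ is the Euclidean Laplacian.

Put $s_0=h$, $s_1=Kh$, and $s_{j+1}=(K+1)s_j$ for $j\geq1$. Let $J$ be the last index with $s_J\leq K^{-20}$. Then $J\leq1/\sigma$ and $s_J\geq K^{-22}$. Define
\[
\varphi_{0,v}=L(u),\qquad\varphi_{j,v}=L\big((s_j/h)^{d/4}u_{s_j,v}\big)\quad(1\leq j\leq J).
\]
Let $r_j=\sqrt{hs_j}\,K^2$, and let $B_{j,v}\psi(t_0,e)$ be the average of $\psi(t_0+t,\phi^y\phi^{tv}(eO))$ over
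\begin{equation}\label{box}
|t|\leq s_jK^2,\qquad y\in[-r_j,r_j]^d,\qquad O\in O(d),\quad\operatorname{dist}(O,\mathrm{Id})\leq r_j .
\end{equation}

\subsection*{The upper bound}
In the next two lemmas the constants may depend on $\sigma$.

\begin{lemma}\label{onestep}
For $0\leq j<J$ and $|v|\leq5$ we have, uniformly on $\R\times\cF$,
\[
(s_j/h)^{d/2}\int_{|v'-v|\leq\sqrt{h/s_j}}\exp(B_{j,v}\varphi_{j+1,v'})\,dv'\leq h^{-o(1)}\exp(B_{j,v}\varphi_{j,v}).
\]
\end{lemma}

\begin{proof}
By the convexity of $f\mapsto\log\int e^f$, it suffices to prove the inequality with $O$ fixed in \eqref{box}, and we may take $O=\mathrm{Id}$. Put $s=s_j$ and $Q=[-K^2,K^2]^{1+d}$. In the chart at $(t_0,e,v)$ let
\[
U^\flat(t,x)=(s/h)^{d/4}\,\sU(st,\sqrt{hs}\,x),\qquad U=\chi_0(t/K^2,x/K^2)\,U^\flat,
\]
where $\chi_0\in C_c^\infty((-4,4)^{1+d})$ equals $1$ on $[-3,3]^{1+d}$. Set $k_0=0$ if $j=0$ and $k_0=1$ otherwise, so that $s_{j+1}=(K+k_0)s$.

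\emph{Step 1: the spectrum of $U$.} Let $\cS=i\partial_t+\frac12\Delta_x$. Let $\mathfrak D$ be the class of differential operators $\sum a_\alpha(t/K^2,x/K^2)\partial_x^\alpha$ with $a_\alpha$ bounded in $C^\infty$. After rescaling, all coefficients on the right of \eqref{chart} are $O(s^2K^4)$ in this class, because $h\leq s\leq K^{-20}$. Hence $\cS U^\flat=K^{-2}\cD U^\flat$ on $4Q$, with $\cD\in\mathfrak D$ of order two. Since $[\cS,\mathfrak D]\subset K^{-2}\mathfrak D$, induction gives
\[
\cS^nU=K^{-2n}\cD_nU^\flat,
\]
where $\cD_n\in\mathfrak D$ has order at most $2n$ and coefficients supported in the interior of $4Q$. So the Fourier coefficients of $U$ on $10Q$ are at most
\[
C_nh^{-C}(1+|\xi|)^{2n}\big(1+K^2\big|\tau-|\xi|^2/2\big|\big)^{-n},
\]
with $C$ independent of $n$. Multiply them by $e^{-k_0|\xi|^2/2}$, and let $G$ be the trigonometric polynomial obtained by keeping the frequencies with
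\begin{equation}\label{thin}
|\xi|\leq K^{1/10},\qquad\big|\tau-|\xi|^2/2\big|\leq K^{-3/2}.
\end{equation}
The moduli of the discarded coefficients have sum $O(h^\infty)$. For $|\xi|>K^{1/10}$ this uses the Gaussian factor if $j\geq1$. If $j=0$, it uses the fact that every derivative of $U$ is $O(h^{-d-1})$.

\emph{Step 2: comparison with flat wave packets.} Let $1\leq k\leq K+1$, $|w|\leq1$ and $v'=v+\sqrt{h/s}\,w$. Put
\[
H=k^{d/4}e^{k\Delta_x/2}(e^{-iw\cdot x}U),\qquad
\widetilde H(t,x)=(ks/h)^{d/4}\,u_{ks,v'}\big(t_0+st,\phi^{\sqrt{hs}\,x}\phi^{stv}e\big).
\]
Note that $|H|=k^{d/4}|e^{-k|D_x-w|^2/2}U|$. We claim that
\begin{equation}\label{compare}
\avg_Q|L(\widetilde H)-L(H)|\leq C .
\end{equation}
In normal coordinates at a frame $e'$, the point $\pi\phi^{y'}\phi^ye'$ is $y+y'+\beta(y,y')$. The smooth function $\beta$ vanishes to third order at the origin, because the Christoffel symbols vanish there. For $|y|+|y'|\leq Cr_j$, both $\beta/h$ and $\beta/\sqrt{hs}$ are $O(s^2K^6)$. Take $x'=(y'+\beta)/\sqrt{hs}$ as integration variable in \eqref{packet}. Up to a factor of modulus one and an error $O(h^\infty)$, we find that $\widetilde H(t,x)$ equals
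\[
k^{d/4}(2\pi k)^{-d/2}\int_{|x'|\leq K^2}e^{-|x'|^2/(2k)}\,(1+a(x'))\,e^{-iw\cdot(x+x')}\,U(t,x+x')\,dx',
\]
where $a$ depends on $(t,x)\in Q$ and satisfies $|\partial^\alpha a|\leq C_\alpha K^{-2-2|\alpha|}$. Expand $a$ by Taylor's formula to a large fixed order $n$, so that the remainder contributes $o(1)$. A monomial $x'^\alpha$ produces derivatives of $H$ of order at most $|\alpha|$, with coefficients $O(k^{|\alpha|})$. By Cauchy's estimates,
\[
\big||\widetilde H|-|H|\big|(t,x)\leq CK^{-2}\sum_{|\alpha|\leq n}|\partial_x^\alpha H(t,x)|+o(1)
\leq o(1)\Big(1+\sup_{|\zeta|_\infty\leq\Lambda^{-6}}|H(t,x+\zeta)|\Big).
\]
The function $H$ is entire in $x$ and bounded by $h^{-C}$ for $|\operatorname{Im}x|_\infty\leq1$. By Lemma A(i), the last supremum is at most $C(1+|H(t,x)|)$ outside a proportion $O(1/\Lambda)$ of $Q$. Outside this exceptional set $L(\widetilde H)-L(H)=O(1)$, and on it the difference is $O(\Lambda)$. This proves \eqref{compare}.

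\emph{Step 3: conclusion.} By Steps 1 and 2, and the composition rule for Gaussians as in \eqref{scale}, it suffices to show that
\[
\int_{|w|\leq2}\exp\big(\avg_QL(K^{d/4}e^{-K|D_x-w|^2/2}G)\big)\,dw\leq K^{o(1)}\exp\big(\avg_QL(G)\big).
\]
We have $e^{-K|D_x-w|^2/2}G=e^{K\cS}G_{K,w}$. By \eqref{thin}, we may replace $e^{K\cS}$ by its Taylor polynomial of large fixed degree, which changes the averages by $o(1)$. Pass to $e^{-it/K}G\in\cE_d$ and rescale with parameters $(K,w)$. The Taylor polynomial becomes a fixed differential operator with constant coefficients, and $Q$ becomes a convex set containing a unit ball. By \eqref{deriv}, this operator can be removed at the cost of a factor $\Lambda^C$. What remains is Lemma \ref{local} with $\kappa=0$.
\end{proof}

Put $R_0=5$, $R_j=4-j/J$ for $1\leq j\leq J$, and
\[
I_j=\int_{|v|\leq R_j}\int_{|t|\leq T+R_j}\int_\cF\exp\big(B_{j,v}(\varphi_{j,v}+V)\big)\,de\,dt\,dv .
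\]

\begin{lemma}\label{upper}
We have
\[
I_J\leq h^{-o(1)}\Big(h^{-2}+h^{-\delta}\int_0^T\|u(t)\|_Y^2\,dt\Big).
\]
\end{lemma}

\begin{proof}
Let $|v'-v|\leq\sqrt{h/s_j}$. We first check that
\begin{equation}\label{nested}
\|B_{j+1,v'}B_{j,v}-B_{j+1,v'}\|_{L^\infty\to L^\infty}\leq CK^{-1/2}.
\end{equation}
Take parameters $(t',y',O')$ at level $j+1$ and $(t'',y'',O'')$ at level $j$ in \eqref{box}. Write the frame reached by the two successive moves as $\phi^y\phi^{(t'+t'')v'}(eO)$. When $y''=0$, $O''=\mathrm{Id}$ and $v=v'$, we have $(y,O)=(y',O')$ if either $y'=0$ or $t''=0$. In general,
\[
|y''|+\operatorname{dist}(O'',\mathrm{Id})+|t''||v-v'|\leq Cr_j .
\]
By smoothness, the map $(y',O')\mapsto(y,O)$ therefore moves points by at most $C(r_j+|t''|r_{j+1})\leq CK^{-1/2}r_{j+1}$, and its differential is $\mathrm{Id}+O(r_j+|t''|)$. The shift $t''$ is a fraction $O(1/K)$ of the range of $t'$. This proves \eqref{nested}.

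Now multiply the inequality of Lemma \ref{onestep} by $\exp(B_{j,v}V)$ and integrate. Since $B_{j+1,v'}$ is an average of measure preserving maps, convexity and \eqref{nested} give $I_{j+1}\leq h^{-o(1)}I_j$, as in Lemma \ref{refined}. Finally, again by convexity,
\[
I_0\leq C\int_{|t|\leq T+6}\int_Me^V(1+|u|^2).\qedhere
\]
\end{proof}

\subsection*{The lower bound}
From now on, constants denoted by $C$ and $c$ do not depend on $\sigma$. It remains to pass from the time scale $s_J$ to times of order one. Since the metric need not be analytic, we apply Jensen's inequality along approximately holomorphic half-discs.

Let $\cH^k$, $k\in\mathbb Z$, be the space with norm $\|(1+|x|^2-\Delta_x)^{k/2}W\|_{L^2(\R^d)}$. Consider distributions $W$ such that
\begin{equation}\label{nondeg}
\|W\|_{\cH^{-k}}\leq C,\qquad\|W\|_{\cH^{-k-1}}\geq c ,
\end{equation}
with $k$ fixed. For a complex symmetric matrix $\Theta$ with $\operatorname{Im}\Theta\leq0$, put
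\[
F(\Theta,\cdot)=e^{-\frac i2\Theta D_x\cdot D_x}W,\qquad\text{and, if $\operatorname{Im}\Theta<0$,}\qquad\Phi=\log\big(|F|^2+h^{1/2}\big).
\]

\begin{lemma}\label{model}
Fix $\theta>0$. Let $\Theta(t)$, $|t|\leq3\theta$, be real symmetric matrices, bounded in $C^\infty$, with $\dot\Theta\geq c$. Let $\widetilde\Theta(t)=\Theta(t)-is_J\dot\Theta(t)+O(s_J^2)$ be symmetric and continuous in $t$. If $W$ satisfies \eqref{nondeg}, then on $[-\theta,\theta]\times[-1,1]^d$ the function $\Phi(\widetilde\Theta(t),x)$ is at most $C\log K$, and its average is at least $-C\log K$.
\end{lemma}

\begin{proof}
In this proof $s_J\leq s\leq\Lambda^{-1/2}$, and $\Theta$ denotes a bounded symmetric matrix with $\operatorname{Im}\Theta\leq-cs$. Pairing $\widehat W$ with a Gaussian shows that $F$ is holomorphic in $(\Theta,x)$ and
\begin{equation}\label{growth}
|F(\Theta,x)|\leq Cs^{-C}(1+|x|)^Ce^{C|\operatorname{Im}x|^2/s}.
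\end{equation}
Hence $\Phi\leq\mu_0:=C\log K$ for $x\in[-1,1]^d$. The function
\[
\Psi(\Theta)=\avg_{[-1,1]^d}\Phi(\Theta,\cdot)-\mu_0\leq0
\]
is plurisubharmonic. We need two further properties:
\begin{gather}
\Psi(\Theta)\geq-\mu_0-C/s,\label{crude}\\
|\Psi(\Theta+E)-\Psi(\Theta)|\leq C\quad\text{for symmetric $E$ with }\|E\|\leq s\Lambda^{-8}.\label{stable}
\end{gather}

The set defined by \eqref{nondeg} is compact in $\cH^{-k-1}$. The distribution $F(\Theta,\cdot)$ never vanishes identically, and it depends continuously on $(W,\Theta)$ for $\operatorname{Im}\Theta\leq0$. By compactness, $|F(\Theta,x)|\geq c$ at some real point with $|x|\leq C$. Now \eqref{crude} follows from \eqref{growth} and Lemma A(ii).

For \eqref{stable}, use the series
\[
F(\Theta+E,x)=\sum_{n\geq0}\frac1{n!}\big(\tfrac i2E\partial_x\cdot\partial_x\big)^nF(\Theta,x).
\]
The function $\zeta\mapsto F(\Theta+\zeta E,x)$ is bounded by $K^C$ for $|\zeta|\leq\Lambda$, so the terms with $n>\Lambda$ have sum $O(h)$. By Cauchy's estimates, the term of index $n\leq\Lambda$ is at most $(C/\Lambda)^n$ times the supremum of $|F(\Theta,\cdot)|$ on the polydisc of radius $\Lambda^{-3}\sqrt s$ about $x$. Lemma A(i), in the variable $x/\sqrt s$, gives $\Psi(\Theta+E)\leq\Psi(\Theta)+C$. Exchanging the two matrices proves \eqref{stable}.

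Let $\Theta_t(\zeta)=\sum_{n\leq40}\Theta^{(n)}(t)\zeta^n/n!$ and $f(t,s)=\Psi(\Theta_t(-is))$. For small $\zeta$ in the lower half-plane, $\operatorname{Im}\Theta_t(\zeta)\leq c\operatorname{Im}\zeta$. So $\Psi\circ\Theta_t$ is subharmonic and nonpositive on the half-disc
\[
|\zeta+is|<\sqrt s,\qquad\operatorname{Im}\zeta<-s .
\]
On its diameter, $\Theta_t(t'-is)-\Theta_{t+t'}(-is)=O(s^{20})$, so \eqref{stable} applies. Evaluating at $\zeta=-2is$ gives
\[
f(t,2s)\leq\int f(t+t',s)\,d\nu_s(t')+C .
\]
Here $\nu_s$ is the harmonic measure of the diameter. It is supported in $[-\sqrt s,\sqrt s]$ and has mass between $1-C\sqrt s$ and $1$.

Iterate from $s_J$ up to a value $s_*\in[\Lambda^{-1/2}/2,\Lambda^{-1/2}]$, which takes $O(\log K)$ steps. We obtain a measure $\nu$ on $[-\theta,\theta]$, of mass at least $1/2$, such that
\[
f(t,s_*)\leq\int f(t+t',s_J)\,d\nu(t')+C\log K,\qquad|t|\leq2\theta .
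\]
By \eqref{crude}, the left-hand side is at least $-C\log K$, since $\sqrt\Lambda\leq\log K$ for small $h$. Integrating in $t$ and using $f\leq0$, we get $\int_{-\theta}^\theta f(t,s_J)\,dt\geq-C\log K$. Finally, \eqref{stable} allows us to replace $\Theta_t(-is_J)$ by $\widetilde\Theta(t)$.
\end{proof}

Fix a small $\theta>0$, depending only on $M$ and $T$. Let $\mathcal A_v\psi(t_0,e)$ be the average of $\psi(t_0+t,\phi^{tv}\phi^{\sqrt h\,x}(eO))$ over
\[
|t|\leq\theta,\qquad x\in[-1,1]^d,\qquad\operatorname{dist}(O,\mathrm{Id})\leq\sqrt h .
\]
Put $m(e,v)=h^{-d/4}|u_{1,v}(0,e)|$.

\begin{lemma}\label{lower}
If $\sigma$ is small enough, there is a set $\mathcal G\subset\cF\times\{T_0/T\leq|v|\leq2\}$ such that $\int_{\mathcal G}m^2\,de\,dv\geq ch^{-2}$ and
\[
\mathcal A_v\varphi_{J,v}(t_0,\phi^{t_0v}e)\geq\log m(e,v)^2-C\log K\qquad\text{for }(e,v)\in\mathcal G,\quad0\leq t_0\leq T .
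\]
\end{lemma}

\begin{proof}
In any chart, put $U(t,x)=h^{-d/4}\chi(\sqrt h\,x)\,\sU(t,\sqrt h\,x)$.

\emph{Step 1: choice of $\mathcal G$.} Use the chart at $(0,e,v)$. We have
\[
\|U\|_{\cH^{-2d}}\leq C\|\langle D_x\rangle^{-d}\langle x\rangle^{-d}U\|_{L^2}.
\]
Plancherel's formula in $v$ and the invariance of $de$ give
\[
\iint m^2\,de\,dv\geq ch^{-2},\qquad\iint\|U(0)\|_{\cH^{-2d}}^2\,de\,dv\leq Ch^{-2}.
\]
The function $u_0$ is microlocalized on the unit cosphere bundle \cite{Zw}. So the region $||v|-1|>1-T_0/T$ contributes $O(h^\infty)$ to the first integral. Let $\mathcal G$ be the set where
\[
||v|-1|\leq1-T_0/T,\qquad m\geq1,\qquad\|U(0)\|_{\cH^{-2d}}\leq C_0m .
\]
If $C_0$ is large, then $\int_{\mathcal G}m^2\geq ch^{-2}$.

\emph{Step 2: propagation.} Let $\mathcal T(t)$ be the propagator of $-\frac12\Delta_x+\frac12\sR(t)x\cdot x$. For bounded times it is bounded on each $\cH^k$, and so is its inverse. By \eqref{chart},
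\[
\big(i\partial_t+\tfrac12\Delta_x-\tfrac12\sR x\cdot x\big)U=\sqrt h\,\cD U+\rho,
\]
where $\cD:\cH^{-k}\to\cH^{-k-4}$ is uniformly bounded for each $k$. The term $\rho$ comes from the cutoff. It is bounded by a fixed power of $1/h$ and supported where $|x|$ is comparable to $h^{-1/2}$. So it is $O(\sqrt h)$ in $\cH^{-k}$ for large $k$. Starting from the bound $\|U\|_{L^2}\leq h^{-C}$, we apply Duhamel's formula a fixed number of times and obtain, in any chart and for any $m\geq1$,
\begin{equation}\label{propag}
\|U(0)\|_{\cH^{-k}}\leq Cm\quad\Longrightarrow\quad\sup_{|t|\leq T+1}\|U(t)-\mathcal T(t)U(0)\|_{\cH^{-k'}}\leq C'\sqrt h\,m .
\end{equation}
Here $k'$ depends only on $k$ and $d$.

Let $(e,v)\in\mathcal G$. The number $m$ is the modulus of the pairing of $U(0)$ with a fixed Gaussian. By \eqref{propag}, $U(t_0)/m$ therefore satisfies \eqref{nondeg} for $0\leq t_0\leq T$, with some $k=k(d)$.

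Now pass to the chart at $(t_0,e',v)$, where $e'=(\phi^{t_0v}e)O$ and $\operatorname{dist}(O,\mathrm{Id})\leq\sqrt h$. Its initial datum differs from $U(t_0)$ by a rotation and a modulation of bounded frequency. So it has the form $mW$ with $W$ satisfying \eqref{nondeg}, and \eqref{propag} applies in this chart too.

\emph{Step 3: reduction to Lemma \ref{model}.} In the new chart, let $\ddot\sJ=-\sR\sJ$ with $\sJ(0)=\mathrm{Id}$ and $\dot\sJ(0)=0$. We choose $\theta$ so small that $\|\sJ-\mathrm{Id}\|\leq1/4$ for $|t|\leq3\theta$. Put $\Theta(t)=\int_0^t(\sJ^T\sJ)^{-1}$. The matrix $\dot\sJ\sJ^{-1}$ is symmetric, and differentiation shows that
\begin{equation}\label{lens}
\mathcal T(t)W(x)=(\det\sJ)^{-1/2}\,e^{\frac i2\dot\sJ\sJ^{-1}x\cdot x}\,F(\Theta(t),\sJ^{-1}x).
\end{equation}
For $x\in[-1,1]^d$, the geodesic $\pi\phi^{tv}\phi^{\sqrt h\,x}e'$ has position $\sqrt h\,\sJ x+O(h)$ and momentum $v+\sqrt h\,\dot\sJ x+O(h)$ in this chart. Write $s=s_J$, and express \eqref{packet} in the chart as in Step 2 of Lemma \ref{onestep}. The resulting test function differs from the flat Gaussian by $O(\sqrt h\,s^{-C})$ in $\cH^{k'}$. By \eqref{propag}, the value of $m^{-1}h^{-d/4}|u_{s,v}|$ at $(t_0+t,\phi^{tv}\phi^{\sqrt h\,x}e')$ is
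\[
\Big|(2\pi s)^{-d/2}\int e^{-|x'|^2/(2s)-i\dot\sJ x\cdot x'}\,\mathcal T(t)W(\sJ x+x')\,dx'\Big|+O(\sqrt h\,s^{-C}).
\]
The error is $O(h^{1/3})$ if $\sigma$ is small. By \eqref{lens}, the main term is comparable to $|F(\widetilde\Theta(t),x)|$, where
\[
\widetilde\Theta=\Theta-i\big(s^{-1}\sJ^T\sJ-i\sJ^T\dot\sJ\big)^{-1}=\Theta-is\dot\Theta+O(s^2).
\]

Where $|F|\geq h^{1/4}$, we deduce that $\varphi_{J,v}\geq\log m^2+\Phi-C\log K$. Elsewhere $\Phi\leq-\Lambda/3$, while $\varphi_{J,v}\geq0\geq\log m^2-C\Lambda$. In both cases
\[
\varphi_{J,v}\geq\log m^2-C|\Phi|-C\log K .
\]
By Lemma \ref{model}, the average of $|\Phi|$ in $(t,x)$ is at most $C\log K$. Averaging in $O$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Since $r_J\leq K^{-8}\sqrt h$ and $s_JK^2\leq K^{-18}$, the argument for \eqref{nested} shows that $\mathcal A_vB_{J,v}-\mathcal A_v=O(K^{-8})$ on $L^\infty$. Convexity and the invariance of $de$ then give
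\[
I_J\geq c\int_{\mathcal G}\exp\Big(\frac1T\int_0^T\mathcal A_v(\varphi_{J,v}+V)(t_0,\phi^{t_0v}e)\,dt_0\Big)\,de\,dv .
\]

Let $(e,v)\in\mathcal G$ and $\gamma(t)=\pi\phi^{tv}e$. Fix $t$ and $O$ in the definition of $\mathcal A_vV(t_0,\phi^{t_0v}e)$, and let $x$ run over $[-1,1]^d$. If $\theta$ is small, the corresponding points of $M$ cover $B(\gamma(t_0+t),\sqrt h/4)$, with Jacobian comparable to $h^{d/2}$. The geodesic $\gamma|_{[0,T]}$ has length at least $T_0$. So \eqref{G} yields
\[
\frac1T\int_0^T\mathcal A_vV(t_0,\phi^{t_0v}e)\,dt_0\geq c_1\delta\Lambda,
\]
where $c_1>0$ depends only on $M$, $\omega$ and $T$. By Lemma \ref{lower},
\[
I_J\geq c\,h^{-2-c_1\delta+C\sigma}.
\]
Choose $\sigma$ so that $C\sigma\leq c_1\delta/2$. Comparison with Lemma \ref{upper} shows that $h^{-\delta}\int_0^T\|u(t)\|_Y^2\,dt\geq h^{-2}$ for small $h$. Since $\|u_0\|_X^2=h^{-2}$, this is the required inequality.
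\end{proof}

\section{Application to the Schr\"odinger equation and to damped waves}\label{sec6}

\begin{theorem}
Assume \eqref{G}. For all $T>0$ and $\eps>0$ there is $C>0$ such that
\[
\|z_0\|_{-\eps}^2\leq C\int_0^T\|e^{it\Delta}z_0\|_Y^2\,dt,\qquad z_0\in X .
\]
\end{theorem}

\begin{proof}
Assume $\eps<1/2$ and let $z=e^{it\Delta}z_0$. We use $\eta_\lambda$ and $\chi$ from Section \ref{sec3}, now with any nondegenerate compact interval $I\subset(0,T)$. We have $\eta_\lambda(-D_t)z=e^{it\Delta}\eta_\lambda(A^2)z_0$. Apply Theorem \ref{high}, with $h=\lambda^{-1/2}$ and $\delta=2\eps$, on at least $c/h$ disjoint subintervals of $I$ of length $h(T_0+1)/2$. Since $z=(1+i\partial_t)(1-\Delta)^{-1}z$, we obtain as for \eqref{piece}
\[
\|\eta_\lambda(A^2)z_0\|_X^2\leq C\lambda^\eps\int_\R\|\eta_\lambda(-D_t)(\chi z)\|_Y^2\,dt+C_n\lambda^{-n}\|z_0\|_{-1}^2 .
\]
Multiply by $\lambda^{-\eps-1/4}$ and integrate. The term $\|z_0\|_{-1}^2$ is removed exactly as in Section \ref{sec3}.
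\end{proof}

Next let $0\leq a\in L^\infty(M)$, and consider
\begin{equation}\label{damped}
\partial_t^2z-\Delta z+a\,\partial_tz=0,\qquad E(t)=\|\nabla z(t)\|_X^2+\|\partial_tz(t)\|_X^2 .
\end{equation}
We say that $a$ satisfies the generalized geometric control condition if \eqref{G} holds with the proportion of $\omega$ in each ball replaced by the average of $a$ over that ball. This condition is necessary for uniform exponential decay of $E$ \cite{BG2}.

\begin{theorem}
If $a$ satisfies the generalized geometric control condition, then for all $\beta>0$ and $n>0$ the solutions of \eqref{damped} satisfy
\[
E(t)\leq C_{\beta,n}\,t^{-n}\big(\|z(0)\|_{1+\beta}^2+\|\partial_tz(0)\|_\beta^2\big),\qquad t\geq1 .
\]
\end{theorem}

\begin{proof}
For small $c>0$, the set $\omega=\{a\geq c\}$ satisfies \eqref{G}. Let $\lambda\geq1$ and $f=(-\Delta-\lambda^2+i\lambda a)z$. Then
\[
\lambda\int_Ma|z|^2\leq\|f\|_X\|z\|_X,\qquad\|(A-\lambda)z\|_X\leq\lambda^{-1}\|f\|_X+\|az\|_X .
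\]
Inserting these bounds in \eqref{hautus} gives $\|z\|_X\leq C\lambda^{2\eps-1}\|f\|_X$. Moreover, $a$ annihilates no eigenfunction of $\Delta$. By the theorem of Borichev and Tomilov \cite{BT}, in the form given in \cite[Proposition 2.4]{AL}, these two facts imply
\[
E(t)^{1/2}\leq Ct^{-1/(2\eps)}\big(\|z(0)\|_2+\|\partial_tz(0)\|_1\big).
\]
Since $\eps>0$ is arbitrary, interpolation with $E(t)\leq E(0)$ finishes the proof.
\end{proof}

\section*{Appendix}

\begin{lemmaA}
Let $\varphi$ be continuous and plurisubharmonic near the subset of $\mathbb C^n$ specified in each case.
\begin{itemize}
\item[(i)] Let $Q\subset\R^n$ be a bounded convex set containing a unit ball. Suppose that $\varphi$ has oscillation at most $\Lambda$ on $\{x+w:x\in Q,\ |w|_\infty\leq1/4\}$. Then for $0<r\leq2^{-9}$,
\[
\avg_{x\in Q}\Big(\sup_{|w|_\infty\leq r}\varphi(x+w)-\varphi(x)\Big)\leq C_n\Lambda r^{1/3}.
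\]
\item[(ii)] Let $R\geq2$, let $\varphi$ be defined on $\{|w|_\infty\leq2R\}$, and put $\mu(\rho)=\max_{|w|_\infty\leq\rho}\varphi(w)$. Then
\[
\mu(2R)-\avg_{[-1,1]^n}\varphi\leq C_{n,R}\big(\mu(2R)-\mu(R)\big).
\]
\end{itemize}
\end{lemmaA}

\begin{proof}
(i) We may assume $-\Lambda\leq\varphi\leq0$. Put $\rho=r^{1/3}$. The Poisson kernel of the polydisc of radius $\rho^2$ is $1+O(\rho)$ at the points with $|w|_\infty\leq\rho^3$. Hence
\[
\sup_{|w|_\infty\leq r}\varphi(x+w)\leq\avg_{|w_1|=\dots=|w_n|=\rho^2}\varphi(x+w)+C\Lambda\rho .
\]
Fix $w$ on this torus. In each variable, use the upper or lower half-disc of radius $\rho$ that contains $w_j$. Seen from $w_j$, its arc has harmonic measure $O(\rho)$. Since $\varphi\leq0$, we get
\[
\varphi(x+w)\leq\int\varphi(x+y)\,d\nu_w(y),
\]
where $\nu_w$ is supported in $[-\rho,\rho]^n$ and has mass between $1-C\rho$ and $1$. For such $y$, convexity gives $|Q\triangle(Q+y)|\leq C\rho|Q|$. Averaging over $Q$ proves (i).

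(ii) The value $\mu(R)$ is attained at a point $w$ with $|w_j|=R$ for all $j$. In the domain $\{|\zeta|<2R\}\setminus[-1,1]$, the harmonic measure seen from $w_j$ dominates $c_R\,dx$ on $[-1,1]$. Applying this in each variable to the nonpositive function $\varphi-\mu(2R)$ gives
\[
\mu(R)-\mu(2R)\leq c_R^{\,n}\int_{[-1,1]^n}\big(\varphi-\mu(2R)\big)\,dx .\qedhere
\]
\end{proof}

\end{document}
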